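\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cL}{\mathcal L}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\ve}{\varepsilon}
\newcommand{\sump}{\sideset{}{'}\sum}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem*{MLem}{Main Lemma}
\newtheorem*{Pro}{Proposition}
\numberwithin{equation}{section}
\numberwithin{Lem}{section}

\begin{document}

\title{\normalsize\bf The additive theory of primes on the logarithmic scale.
Selberg's theorem along polynomials, and the Goldbach and Generalized Twin Prime
Problems with few shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The explicit formula of Pintz \cite{Pin1} describes the major arcs in the Goldbach
and Generalized Twin Prime Problems by a bounded number of zeros of $L$-functions
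close to the line $\sigma=1$. The Generalized Riemann Hypothesis (GRH) for Dirichlet
$L$-functions has now been proved by Alp\"oge, with Claude (see the account of Banks
\cite{Ban}), so these zeros do not exist. We use this theorem freely. A reader who
prefers to do so may regard Theorems 1--4 as conditional on GRH.

The minor arcs remain a difficulty even under GRH. Put $\cL=\log X$ and
\begin{equation}
S(\alpha)=\sum_{p\le X}e(p\alpha)\log p,\qquad e(x)=e^{2\pi ix},
\end{equation}
\begin{equation}
R(m)=\int_0^1S^2(\alpha)e(-m\alpha)\,d\alpha,\qquad
R'(m)=\int_0^1|S(\alpha)|^2e(-m\alpha)\,d\alpha .
\end{equation}
These count, with weights, the solutions of $m=p+p'$ and $m=p-p'$. If
$\widehat c(\alpha)=\sum c(h)e(-h\alpha)$, then Parseval's identity gives
\begin{equation}\label{pars}
\sum_hc(h)R(m+h)\ll X\cL\,\|\widehat c\,\|_\infty .
\end{equation}
Since $R(m)$ has expected order $X$, a factor $\cL$ is lost. For an average over a
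sparse set of $K$ shifts one cannot hope for more than $\widehat c\ll K^{-1/2}$ on the
minor arcs. So \eqref{pars} needs at least $\cL^2$ shifts.

The known results on short intervals also stop at $\cL^2$ or above. Selberg \cite{Sel}
showed on RH that almost all intervals $[n,n+H]$, $n\le X$, contain primes if
\begin{equation}
H/\cL^2\to\infty .
\end{equation}
Consequently every interval $[X,X+C\cL^2]$ contains a Goldbach number (K\'atai;
Montgomery and Vaughan \cite{MV}). Pintz \cite{Pin2} proved recently that $2.8\%$ of the
even numbers in such an interval are Goldbach numbers. For almost all of them,
Kaczorowski, Perelli and Pintz \cite{KPP} need $H/\cL^6\to\infty$. The conjectured
condition in Selberg's theorem is
\begin{equation}\label{cram}
H/\cL\to\infty .
\end{equation}
This is known only under further hypotheses, such as the pair correlation conjecture
\cite{HB} or the prime tuples conjecture \cite{Gal2}.

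We will prove that the sharp condition \eqref{cram} is the right one when the interval
$n+1,\dots,n+K$ is replaced by $n+f(1),\dots,n+f(K)$, for \emph{every} polynomial $f$
of degree at least $2$. For example, almost all $n\le X$ can be written as
\begin{equation}\label{sq}
n=p+k^2,\qquad 1\le k\le K,
\end{equation}
if and only if $K/\cL\to\infty$. Thus Selberg's theorem remains true when only the
square shifts are kept, and in this form it is best possible. We also obtain, around
\emph{every} $m$, the Hardy--Littlewood formulas for $R$ and $R'$ on almost all of a
set of only $\cL^{1+\ve}$ shifts, provided that its additive energy is small.

Without a restriction on $k$, \eqref{sq} for almost all $n$ is due to Davenport and
Heilbronn \cite{DH}; see also Baier and Zhao \cite{BZ}. The classical argument, based
on GRH and \eqref{pars}, reaches about $K=\cL^{3/2}$ for squares and $K=\cL^2$ for
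cubes. The closest earlier results on the scale $\cL$ use much more averaging. Ruzsa
\cite{Ruz} reached it with a random set of shifts. Skorobogatov and Sofos \cite{SS}
reached $\cL^{1+\ve}$ for almost all polynomials, with all coefficients varying. Here
only the constant term varies.

The main tool is an unconditional inequality which replaces the factor $\cL$ in
\eqref{pars} by $(\log\cL)^4$ when the shifts are small. We cut the sum into short
blocks. In each block it is a bilinear form, whose matrix may be restricted to the rows
and columns surviving a sieve. The survivors imitate a random set up to moments of
order $\log\cL$, and this suffices to estimate the norm of the restricted matrix.

The passage from primes to a pseudorandom sieve is the transference idea of Green and
Tao \cite{GT}, used with polylogarithmic shifts by Tao and Ziegler \cite{TZ}. Helfgott
and Radziwi{\l}{\l} \cite{HR} estimated local arithmetic operators by high traces and
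sieves. The random matrix estimate is that of Tropp \cite{Tro}, which builds on work
of Bourgain--Tzafriri and Rudelson--Vershynin.

\section{Statement of results}

Let $\theta(n)=\log n$ if $n$ is a positive prime and $\theta(n)=0$ otherwise. Put
$\ell=\log\cL$. ``Almost all $n\le X$'' means all but $o(X)$, and $A\ge2$ is an
arbitrary constant.

Let $f\in\mathbb Z[x]$ be fixed, of degree $d\ge2$. Let $\rho_n(p)$ be the number of
roots of $n+f(x)$ modulo $p$. We call $n$ \emph{admissible} if $\rho_n(p)<p$ for all
$p$. The admissible $n$ form a non-empty union of residue classes to a fixed modulus.
For $f=\pm x^2$ every $n$ is admissible. Let
\begin{equation}
\fS_f(n)=\prod_{p\le\ell}\frac{p-\rho_n(p)}{p-1},\qquad
\pi_f(n,K)=\#\{1\le k\le K:\ n+f(k)\text{ prime}\}.
\end{equation}

\begin{Thm}
Let $K=K(X)$ be a positive integer. We have $\pi_f(n,K)>0$ for almost all admissible
$n\le X$ if and only if $K/\cL\to\infty$. If this holds and $K\le\cL^A$, then
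\begin{equation}\label{asym}
\pi_f(n,K)=(1+o(1))\,\fS_f(n)K/\cL
\end{equation}
for almost all admissible $n\le X$.
\end{Thm}

\begin{Cor}
There is a constant $C$ such that every large integer $N$ has the form
$p+p'+x^2+y^2$ with $1\le x,y\le C\log N$.
\end{Cor}

Theorem 1 rests on the following evaluation of the variance.

\begin{Thm}
Let $K\le\cL^A$. Suppose that $K/\cL\to\infty$ if $d=2$, and that $K\ge\cL^{3/4}$ if
$d\ge3$. Then
\begin{equation}
\sum_{n\le X}\Big(\sum_{k\le K}\theta(n+f(k))-K\fS_f(n)\Big)^2=XK\cL+o(XK^2).
\end{equation}
\end{Thm}

For $d\ge3$ and $K\sim\lambda\cL$ this says that $\pi_f(n,K)-\lambda\fS_f(n)$ has mean
square $\lambda+o(1)$, which is the value predicted by the Poisson law.

Let $\fS(m)=\sum_q\mu^2(q)c_q(m)/\varphi^2(q)$ be the usual binary singular series. The
proof of Theorem 2 also bounds the least prime in a Goldbach partition.

\begin{Thm}
If $H/\cL^2\to\infty$ and $H\le\cL^A$, then for almost all even $n\le X$
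\begin{equation}
\sum_{p\le H}\theta(n-p)\log p=(1+o(1))\,\fS(n)H .
\end{equation}
\end{Thm}

In the last theorem there is no averaging over the large variable.

\begin{Thm}
Fix $0<\ve\le1$ and an integer $s\ge1$. Let $H\le\cL^A$, and let
$\mathcal U\subset[-H,H]$ be a set of $K\ge\cL^{1+\ve}$ integers with
\begin{equation}\label{energy}
\#\{u_i\in\mathcal U:\ u_1+\dots+u_s=u_{s+1}+\dots+u_{2s}\}
\le K^{2s}H^{-1/2}\cL^{-2-\ve}.
\end{equation}
Then, with $\delta=\ve/9s$, we have uniformly in the integer $m$
\begin{align}
\sum_{u\in\mathcal U}\big|R(m+u)-\fS(m+u)m\big|&\ll KX\cL^{-\delta}
&&(X/2\le m\le X-H),\label{gold}\\
\sum_{u\in\mathcal U,\ u\ne-m}\big|R'(m+u)-\fS(m+u)(X-m)\big|&\ll KX\cL^{-\delta}
&&(0\le m\le X/2).\label{twin}
\end{align}
\end{Thm}

For $\mathcal U=\{f(k):k\le K\}$ and $2s=2^d$, Hua's lemma \cite{Hua} bounds the left
side of \eqref{energy} by $K^{2s-d+o(1)}$. Taking $X=2N$ we obtain

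\begin{Cor}
If $(\log N)^{\max(1,4/d)+\ve}\le K\le(\log N)^A$, then all but $o(K)$ of the even
numbers $N+f(k)$, $k\le K$, are sums of two primes, as $N\to\infty$.
\end{Cor}

\section{Notation}

Throughout, $X$ is large. Implied constants may depend on $f$, $A$ and the other fixed
parameters. A dash denotes summation over reduced residue classes, and integrals
without limits are over $\mathbb R/\mathbb Z$. We write
\begin{equation}
I(\beta)=\sum_{1\le n\le X}e(n\beta),\qquad W=\prod_{p\le\ell}p\le\cL^2 .
\end{equation}
For a given $H$ the major arcs of order $Q$ are
\begin{equation}
\fM(Q)=\{\alpha:\ \|q\alpha\|\le Q/H\text{ for some }1\le q\le Q\}.
\end{equation}
For a matrix $B$, we denote the operator norm by $\|B\|$, the largest modulus of an
entry by $\|B\|_{\max}$, and the largest Euclidean norm of a row or column by
$\|B\|_*$.

\section{Auxiliary results}

The first lemma is Lemma 1 of Gallagher \cite{Gal1}.

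\begin{Lem}\label{gal}
For a finitely supported sequence $a_n$ and $T>0$,
\[
\int_{-1/T}^{1/T}\Big|\sum a_ne(n\beta)\Big|^2d\beta
\ll T^{-2}\int_{-\infty}^{\infty}\Big|\sum_{x<n\le x+T/2}a_n\Big|^2dx .
\]
\end{Lem}

GRH enters only through the next lemma.

\begin{Lem}\label{grh}
For $(b,q)=1$ let $E(x;q,b)=\sum_{n\le x,\ n\equiv b\,(q)}\theta(n)-x/\varphi(q)$. Then
$E(x;q,b)\ll x^{1/2}\log^2qx$ for $x\ge2$. For $q\le h\le\cL^A$,
\begin{equation}\label{prachar}
\sump_{b\,(q)}\int_0^X\big(E(x+h;q,b)-E(x;q,b)\big)^2dx\ll hX\cL^2 .
\end{equation}
\end{Lem}

The first bound is in \cite[\S20]{Dav}. The second is Prachar's extension \cite{Pra} of
Selberg's theorem. It also follows by applying the proof of \cite[Lemma 6]{SV} to each
character modulo $q$.

\begin{Lem}\label{brun}
For $1\le h\le X$ we have $R'(h)\ll Xh/\varphi(h)$. Also $R'(0)=X\cL+O(X)$.
\end{Lem}

This is \cite[Theorem 3.11]{HaR} and the prime number theorem.

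\begin{Lem}\label{tropp}
Let $B$ be an $n\times n$ matrix with zero diagonal. Let $P$ be a diagonal matrix whose
entries are independently $1$ with probability $V$ and $0$ otherwise. If
$r\ge\max(2,2\log n)$, then, with an absolute implied constant,
\begin{equation}
\big(\mathbb E\|PBP\|^r\big)^{1/r}\ll V\|B\|+\sqrt{rV}\,\|B\|_*+r\|B\|_{\max}.
\end{equation}
\end{Lem}

For Hermitian $B$ this is a weakened form of \cite[Theorem 1.1]{Tro}. In general we
apply that case to $(B+B^*)/2$ and $(B-B^*)/2i$.

\begin{Lem}\label{weyl}
There is an $\eta=\eta(d)>0$ such that $|g(\alpha)|^2\ll Q^{-\sigma}$ whenever
$1\le Q\le H^\eta$ and $\alpha\notin\fM(Q)$, in each of the following cases:

{\rm(a)} $g(\alpha)=K^{-1}\sum_{k\le K}e(\alpha f(k))$ and $H=K^d$, with $\sigma=1$ for
$d=2$ and $\sigma=1/d$ for $d\ge3$;

{\rm(b)} $g(\alpha)=\sum_{p\le H}e(-p\alpha)\log p\big/\sum_{p\le H}\log p$, with
$\sigma=1$.
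\end{Lem}

\begin{proof}
(a) Let $Z=K^{1/10}$ and let $a_d$ be the leading coefficient of $f$. Approximate
$a_d\alpha$ by Dirichlet's theorem with a denominator at most $H/Z$. If this
denominator exceeds $Z$, Weyl's inequality \cite[Lemma 2.4]{Vau} gives
$g(\alpha)\ll Z^{-2^{-d}}$. Otherwise $\alpha=a/q+\beta$ with $(a,q)=1$ and
$Q<q(1+H|\beta|)\ll Z$. Then by \cite[Theorems 7.1--7.3]{Vau}
\[
g(\alpha)=\frac1q\sum_{x=1}^qe\Big(\frac{af(x)}q\Big)\cdot
\frac1K\int_0^Ke(\beta f(x))\,dx+O(Z/K).
\]
The first factor is $\ll q^{-\sigma/2}$ (for $d=2$ it is a Gauss sum). The second is
$\ll(1+H|\beta|)^{-1/d}$. This proves (a).

(b) Let $Z=H^{1/10}$ and $\alpha=a/q+\beta$ with $(a,q)=1$, $q\le H/Z$,
$q|\beta|\le Z/H$. For $q>Z$, Vinogradov's estimate \cite[\S25]{Dav} gives
$g(\alpha)\ll Z^{-1/3}$. For $q\le Z$, Lemma \ref{grh} and partial summation give
$g(\alpha)\ll\varphi(q)^{-1}(1+H|\beta|)^{-1}+H^{-1/4}$. Since $\varphi^2(q)\gg q$, this
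proves (b).
\end{proof}

\section{Main Lemma}

This section uses no information about zeros.

\begin{MLem}
Let $|m|\le X$. Let $c$ be a complex sequence supported on $|h|\le\cL^A$, with
$c(-m)=0$. Then
\begin{equation}\label{main}
\sum_hc(h)R(m+h)\ll X\Big(\ell^4\|\widehat c\,\|_\infty
+\ell^{5/2}\cL^{1/2}\|c\|_2+\ell\cL\|c\|_\infty\Big),
\end{equation}
and the same holds with $R'$ in place of $R$.
\end{MLem}

In this section we put
\begin{equation}
H=[\cL^A],\quad \nu=\lceil\log4H\rceil,\quad t=100\nu^2,\quad
y=e^{4\nu^2},\quad z=X^{1/(4t)} .
\end{equation}
Thus $\ell\le\nu\ll\ell$. Let $\xi(n)=1$ if the integer $n$ has no prime factor in
$(y,z]$, and $\xi(n)=0$ otherwise. By Mertens' theorem
\begin{equation}\label{V}
V:=\prod_{y<p\le z}\Big(1-\frac1p\Big)\ll\frac{\log y}{\log z}\ll\frac{\ell^4}{\cL}.
\end{equation}
We write $\mathbb E_x$ for the average over the integers $x\in(-H,X)$.

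\begin{Lem}\label{indep}
If $U\subset[-2X,2X]$ is a set of $r\le2\nu$ integers, then
\begin{equation}
\mathbb E_x\prod_{u\in U}\xi(x+u)=V^r+O(e^{-2\nu^2}).
\end{equation}
\end{Lem}

\begin{proof}
Here $p$ runs over $(y,z]$. Let $\omega(p)\le r$ be the number of classes occupied by
$U$ modulo $p$, and let $e_j$ be the $j$-th elementary symmetric function of the numbers
$\omega(p)/p$. Since $\sum\omega(p)/p\le2\nu\ell\le2\nu^2$, we have
$e_t\le(2e\nu^2/t)^t\le e^{-t}$.

Let $N(x)$ be the number of $p$ dividing $\prod_{u\in U}(x+u)$. For $j\le t$ the Chinese
remainder theorem gives
\[
\mathbb E_x\binom{N(x)}j=e_j+O\big((2\nu z)^t/X\big)=e_j+O(X^{-1/2}).
\]
We apply Bonferroni's inequalities, truncated at order $t$, both to the event $N(x)=0$
and to the product $\prod(1-\omega(p)/p)$. This gives
\[
\mathbb E_x\prod_{u\in U}\xi(x+u)=\prod_p\Big(1-\frac{\omega(p)}p\Big)+O(e^{-t}).
\]
We have $\omega(p)=r$ except for the $O(r^2\cL)$ primes dividing a non-zero difference
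of elements of $U$. All factors lie in $[0,1]$, so the last product differs from $V^r$
by at most
\[
\sum_p\Big|1-\frac{\omega(p)}p-\Big(1-\frac1p\Big)^r\Big|
\ll\frac{r^2+r^3\cL}{y}\ll e^{-2\nu^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the Main Lemma]
Let $\kappa=-1$ in the case of $R$ and $\kappa=1$ in the case of $R'$. Let $\theta_X$ be
the restriction of $\theta$ to $[1,X]$. Consider the sets of integers
\[
J_1=[1,H],\qquad J_2=(-H-m,\,2H-m],\qquad J=J_1\cup J_2 .
\]
Let $B$ be the matrix indexed by $J$ with $B(u,v)=c(u-v-m)$ for $u\in J_1$, $v\in J_2$,
and all other entries zero. Its order is at most $4H$, and its diagonal vanishes because
$c(-m)=0$. It is a restriction of a convolution operator, so
\begin{equation}\label{norms}
\|B\|\le\|\widehat c\,\|_\infty,\qquad\|B\|_*\le\|c\|_2,\qquad
\|B\|_{\max}\le\|c\|_\infty .
\end{equation}
Denote the sum to be estimated by $\Sigma$. Each solution of $p-\kappa p'=m+h$ with
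$|h|\le H$ can be written in exactly $H$ ways as $p=x+u$, $\kappa p'=x+v$ with
$u\in J_1$, $v\in J_2$. Hence
\begin{equation}\label{blocks}
H\Sigma=\sum_{-H<x<X}\ \sum_{u,v\in J}B(u,v)\,\theta_X(x+u)\,\theta_X(\kappa(x+v)).
\end{equation}

Let $P_x$ be the diagonal matrix with entries $\xi(x+u)$, $u\in J$, and put
\[
T(x)=\|P_xBP_x\|,\qquad F(x)=\sum_{u\in J}\theta_X(|x+u|)^2 .
\]
There are $O(z)$ values of $x$ with $|x+u|\le z$ for some $u\in J$. They contribute
$O(HX\|c\|_\infty)$ to \eqref{blocks}. For any other $x$, every prime occurring in the
inner sum has $\xi=1$, so that sum has modulus at most $T(x)F(x)$. Now $F(x)\ll H\cL^2$,
$\sum_xF(x)\ll HX\cL$ and $\cL^{1/(2\nu)}\ll1$. H\"older's inequality therefore gives
\begin{equation}\label{holder}
\begin{aligned}
\sum_xT(x)F(x)&\le\Big(\sum_xT(x)^{2\nu}F(x)\Big)^{1/(2\nu)}
\Big(\sum_xF(x)\Big)^{1-1/(2\nu)}\\
&\ll HX\cL\,\big(\mathbb E_xT(x)^{2\nu}\big)^{1/(2\nu)} .
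\end{aligned}
\end{equation}

Next, $T(x)^{2\nu}\le\operatorname{tr}(P_xB^*P_xB)^\nu$. This trace is a sum of at most
$(4H)^{2\nu}\le e^{2\nu^2}$ terms. Each term is a product of $2\nu$ entries of $B$ or
$B^*$, multiplied by $\prod_{u\in U}\xi(x+u)$ for some $U\subset J$ with $|U|\le2\nu$.
Let $P$ be the random matrix of Lemma \ref{tropp}, with $V$ as in \eqref{V}. Applying
Lemma \ref{indep} to every term, we get
\begin{align*}
\mathbb E_xT(x)^{2\nu}&\le\mathbb E\operatorname{tr}(PB^*PB)^\nu+O(\|c\|_\infty^{2\nu})\\
&\le4H\,\mathbb E\|PBP\|^{2\nu}+O(\|c\|_\infty^{2\nu}).
\end{align*}
Since $(4H)^{1/(2\nu)}\ll1$, Lemma \ref{tropp} with $r=2\nu$ and \eqref{norms} yield
\[
\big(\mathbb E_xT(x)^{2\nu}\big)^{1/(2\nu)}\ll
V\|\widehat c\,\|_\infty+\sqrt{\nu V}\,\|c\|_2+\nu\|c\|_\infty .
\]
Together with \eqref{V}, \eqref{blocks} and \eqref{holder} this proves \eqref{main}.
\end{proof}

\section{Basic results about major arcs}

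\begin{Lem}\label{arcs}
For $2q\le T\le\cL^A$,
\begin{equation}
\sump_{a\,(q)}\int_{-1/T}^{1/T}\Big|S\Big(\frac aq+\beta\Big)
-\frac{\mu(q)}{\varphi(q)}I(\beta)\Big|^2d\beta\ll\frac{qX\cL^2}T .
\end{equation}
\end{Lem}

\begin{proof}
Apply Lemma \ref{gal} to $a_n=\theta(n)e(an/q)-\mu(q)/\varphi(q)$, $1\le n\le X$, and
put $h=T/2$. For $q\le x\le X-h$,
\[
\sum_{x<n\le x+h}a_n=\sump_{b\,(q)}e(ab/q)\big(E(x+h;q,b)-E(x;q,b)\big)+O(1).
\]
We square, sum over $a$ by orthogonality, and integrate. By \eqref{prachar} the result
is $\ll qhX\cL^2$. The remaining $x$ contribute only a power of $\cL$.
\end{proof}

In the next lemma, the second term of the minimum is what allows us to reach the sharp
range for $d=2$.

\begin{Lem}\label{mass}
If $\cL^2\le H\le\cL^A$ and $2\le Q\le\cL^{1/3}$, then
\begin{equation}
\int_{\fM(Q)}|S|^2\ll X\log Q\,
\Big(1+\min\Big(\frac{Q^2\cL^2}H,\ \frac{Q\log Q}{\ell}\Big)\Big).
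\end{equation}
\end{Lem}

\begin{proof}
Lemma \ref{arcs} with $T=qH/Q$ bounds the integral by a constant times
$\sum_{q\le Q}\big(X/\varphi(q)+XQ\cL^2/H\big)$. This gives the first estimate.

For the second, let $r=[\ell/\log Q]-1\ge\ell/(3\log Q)$. Divide the integers $q\le Q$
into at most $1+Q/r$ groups of at most $r$ members, and let $D$ be the product of the
members of one group. Then $D\le Q^r$. Also $D/\varphi(D)\ll\log Q$, since $D$ has no
prime factor above $Q$. If $q$ is in the group and $\|q\alpha\|\le Q/H$, then
$\|D\alpha\|\le Q^{r+1}/H\le1/\cL$. With $T=[\cL/2]$, Lemma \ref{brun} gives
\begin{align*}
\int_{\|D\alpha\|\le1/\cL}|S|^2
&\ll\int|S(\alpha)|^2\Big|\frac1T\sum_{j=1}^Te(jD\alpha)\Big|^2d\alpha\\
&\le\frac1T\Big(R'(0)+2\sum_{j=1}^{T}R'(jD)\Big)\ll X\frac D{\varphi(D)} .
\end{align*}
It remains to sum over the groups.
\end{proof}

\section{A mean square formula}

Let $w_u\ge0$ be weights depending on $X$, with $\sum w_u=1$, supported on $|u|\ll H$,
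where $H\le\cL^A$. Put
\begin{equation}
g(\alpha)=\sum_uw_ue(u\alpha),\qquad b(h)=\sum_uw_uw_{u+h}.
\end{equation}

\begin{Pro}
Suppose that for some fixed $0<\delta\le1/8$ and $0<\sigma\le1$:

{\rm(i)} $b(0)^2+\max_{h\ne0}b(h)\ll\cL^{-1-\delta}$;

{\rm(ii)} $|g(\alpha)|^2\ll Q^{-\sigma}$ whenever $1\le Q\le\cL^\delta$ and
$\alpha\notin\fM(Q)$;

{\rm(iii)} $g(a/q)$ tends to a limit $\gamma(a/q)$ for every fixed $a/q$;

{\rm(iv)} either $H\ge\cL^{2+2\delta}$, or $\sigma=1$ and $H/\cL^2\to\infty$.

\noindent Then, with
$\fS_\gamma(n)=\sum_{q\mid W}\frac{\mu(q)}{\varphi(q)}\sum'_{a\,(q)}\gamma(a/q)e(an/q)$,
\begin{equation}\label{prop}
\frac1X\sum_{n\le X}\Big(\sum_uw_u\theta(n+u)-\fS_\gamma(n)\Big)^2=b(0)\cL+o(1).
\end{equation}
\end{Pro}

\begin{proof}
A fixed reduced fraction $a/q$ with $q\ge2$ lies outside $\fM(q/2)$ for large $X$. So
$|\gamma(a/q)|^2\ll q^{-\sigma}$, and the series
\begin{equation}\label{Gamma}
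\Gamma=\sum_{q\ge1}\frac{\mu^2(q)}{\varphi^2(q)}\sump_{a\,(q)}|\gamma(a/q)|^2
\end{equation}
converges. We expand the square in \eqref{prop}. We may replace $\theta$ by its
restriction to $[1,X]$, since this affects only $O(H)$ values of $n$. By periodicity,
the mean of $\fS_\gamma^2$ is $\Gamma+o(1)$. By Lemma \ref{grh}, the mean of
$\fS_\gamma(n)\sum_uw_u\theta(n+u)$ is
\[
\sum_{q\mid W}\frac{\mu^2(q)}{\varphi^2(q)}\sump_{a\,(q)}\gamma(a/q)\overline{g(a/q)}+o(1)
=\Gamma+o(1).
\]
The last step is dominated convergence, with majorant $q^{-\sigma/2}/\varphi(q)$.
Writing $G=|g|^2$, it remains to prove
\begin{equation}\label{goal}
\frac1X\int|S|^2G=b(0)\cL+\Gamma+o(1).
\end{equation}

Let $s=\lceil2/(\sigma\delta)\rceil$ and $M=\lceil\ell^{5s}\rceil$. We split $G$ into the
trigonometric polynomials $G_2=G(1-G^s)^M$ and $G_1=G-G_2$. Since $0\le G\le1$,
\begin{equation}\label{G12}
0\le G_2\le M^{-1/s}\le\ell^{-5},\qquad0\le G_1\le G\min(1,MG^s).
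\end{equation}

\emph{The contribution of $G_2$.} By (i) and $\sum b(h)=1$,
\[
\int G^2=\sum_hb(h)^2\ll\cL^{-1-\delta},\qquad\int G_1\le M\int G^2\ll M\cL^{-1-\delta}.
\]
Write $G_2=\int G_2+\widehat c$, so that $c(0)=0$. Then $c$ is supported on
$|h|\le\cL^{A+1}$, and
\[
\|\widehat c\,\|_\infty\le\ell^{-5},\qquad\|c\|_2^2\le\int G^2\ll\cL^{-1-\delta},\qquad
\|c\|_\infty\ll M\cL^{-1-\delta}.
\]
Also $\int G_2=b(0)+o(1/\cL)$. The Main Lemma for $R'$, with $m=0$, gives
\begin{equation}\label{minor}
\int|S|^2G_2=R'(0)\int G_2+O(X/\ell)=Xb(0)\cL+o(X).
\end{equation}

\emph{The contribution of $G_1$.} Fix a large constant $Q_0$. Let $Q$ run over the
numbers $2^jQ_0\le\cL^\delta/2$, $j\ge0$. On $\fM(2Q)\setminus\fM(Q)$ we have
\[
G_1\ll Q^{-\sigma}\min(1,MQ^{-\sigma s})
\]
by (ii) and \eqref{G12}. We apply Lemma \ref{mass} to $\fM(2Q)$. In the first case of
(iv), these sets contribute to $X^{-1}\int|S|^2G_1$ in total
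\[
\ll\sum_QQ^{-\sigma}\log Q\ll Q_0^{-\sigma}\log Q_0 .
\]
In the second case there is the additional term
\[
\frac1\ell\sum_Q\min\big(1,(\ell^5/Q)^s\big)\log^2Q\ll\frac{\log^3\ell}\ell=o(1).
\]
Outside these sets and $\fM(Q_0)$ we have $G_1\ll M\cL^{-\sigma\delta s}\le M\cL^{-2}$.
That part contributes $o(1)$ by Parseval's identity.

Finally, the arcs of $\fM(Q_0)$ are disjoint and bounded in number. Since
$H/\cL^2\to\infty$, Lemma \ref{arcs} and Cauchy's inequality allow us to replace
$S(a/q+\beta)$ on them by $\mu(q)I(\beta)/\varphi(q)$, with an error $o(X)$ in the
integral. All but $O(X^{1/2})$ of $\int|I|^2=[X]$ comes from $|\beta|\le X^{-1/2}$. In
that range $G_1(a/q+\beta)=|\gamma(a/q)|^2+o(1)$, by (iii) and \eqref{G12}. So
$\fM(Q_0)$ yields the terms $q\le Q_0$ of \eqref{Gamma}, and
\[
\frac1X\int|S|^2G_1=\Gamma+O(Q_0^{-\sigma}\log Q_0)+o(1).
\]
As $Q_0$ is arbitrary, this and \eqref{minor} prove \eqref{goal}.
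\end{proof}

\section{Proof of Theorems 1--3}

\begin{proof}[Proof of Theorem 2]
Take $w_u=K^{-1}\#\{k\le K:f(k)=u\}$ and $H=K^d$. Since $f$ is eventually monotonic,
$b(0)=1/K+O(1/K^2)$. If $f(k)-f(k')=h\ne0$, then $k-k'$ divides $h$, and each value of
$k-k'$ leaves at most $d-1$ values of $k'$. Hence $b(h)\le K^{-2+o(1)}$, and (i) holds
because $K\ge\cL^{3/4}$.

For small $\delta$, (ii) is Lemma \ref{weyl}(a). Condition (iii) holds with
$\gamma(a/q)=q^{-1}\sum_{x=1}^qe(af(x)/q)$. For $d\ge3$ we have $H\ge\cL^{9/4}$, and for
$d=2$ we are in the second case of (iv). Lastly, averaging the identity
\[
\sum_{q\mid W}\frac{\mu(q)}{\varphi(q)}c_q(n+f(x))
=\frac W{\varphi(W)}\mathbf 1_{(n+f(x),W)=1}
\]
over $x$ modulo $W$ shows that $\fS_\gamma=\fS_f$. The Proposition now gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Fix $p_0$ larger than $d$ and than the modulus of the leading coefficient $a_d$ of $f$.
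For $p>p_0$ we have $\rho_n(p)\le d$, and $\rho_n(p)$ has mean $1$ as $n$ varies.

Suppose that $K/\cL\to\infty$. By monotonicity we may assume $K\le\cL^A$. Theorem 2 gives
\begin{equation}\label{aa}
\sum_{k\le K}\theta(n+f(k))=K\fS_f(n)+o(K)
\end{equation}
for almost all $n\le X$. Fix $p_1>p_0$. By the Chinese remainder theorem, the part of
$\fS_f(n)$ coming from $p_1<p\le\ell$ has mean $1$ and variance $O(1/p_1)$ over a
period. So it is at least $1/2$ for all but $O(X/p_1)$ values $n\le X$. For admissible
$n$ the remaining part is at least $\prod_{p\le p_1}p^{-1}$. Letting $p_1$ grow slowly,
we see that the error in \eqref{aa} is $o(K\fS_f(n))$ for almost all admissible $n$. For
$n>X/\cL$ every prime in \eqref{aa} has weight $(1+o(1))\cL$. This proves \eqref{asym}.

Conversely, suppose that $K\le\lambda\cL$ for arbitrarily large $X$. If $p>p_0$ and
$p\equiv1\pmod d$, then
\[
\sum_{x\,(p)}f(x)^{(p-1)/d}\equiv-a_d^{(p-1)/d}\not\equiv0\pmod p .
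\]
So $f$ does not permute the classes modulo $p$, and $\rho_n(p)\ge2$ for some $n$. For
every other $p>p_0$ we can arrange $\rho_n(p)\ge1$. The sum of $1/p$ over
$p\equiv1\pmod d$ diverges. Hence there are a $p_1$ and an admissible class $n_0$ modulo
$D=\prod_{p\le p_1}p$ such that
\[
\prod_{p\le p_1}\frac{p-\rho_{n_0}(p)}{p-1}\le\frac1{2\lambda}.
\]
By the prime number theorem modulo $D$, the mean of $\pi_f(n,\lambda\cL)$ over the
$n\le X$ in this class is at most $1/2+o(1)$. So $\pi_f(n,K)=0$ for $\gg X$ admissible
$n\le X$.
\end{proof}

\begin{proof}[Proof of Corollary 1]
Take $f=-x^2$. There is a $C$ such that, for all large $N$, at most $N/4$ integers
$n\le N$ have $\pi_f(n,C\log N)=0$. Otherwise we could let $C$ tend to infinity along a
sequence of $N$ and contradict Theorem 1. So for some $n$ both $n$ and $N-n$ have the
form $p+k^2$ with $1\le k\le C\log N$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
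Take $g$ as in Lemma \ref{weyl}(b). Then $b(h)\le\max w_u\ll\ell/H$ for all $h$, which
gives (i). Conditions (ii) and (iv) hold with $\sigma=1$, and (iii) holds with
$\gamma(a/q)=\mu(q)/\varphi(q)$. Thus $\fS_\gamma(n)$ is the Euler product of $\fS(n)$
restricted to $p\le\ell$, and it is $\gg1$ for even $n$. For almost all $n$ we have
$\sum_{p\mid n,\ p>\ell}1/p=o(1)$, and then $\fS(n)=(1+o(1))\fS_\gamma(n)$. Since
$b(0)\cL=o(1)$, the theorem follows from \eqref{prop}.
\end{proof}

\section{Proof of Theorem 4}

We prove \eqref{gold} and indicate the changes for \eqref{twin}. By choosing signs, it
is enough to show that
\begin{equation}\label{signed}
\int S^2(\alpha)g(\alpha)e(-m\alpha)\,d\alpha=m\sum_uw_u\fS(m+u)+O(X\cL^{-\delta})
\end{equation}
whenever $g(\alpha)=\sum_uw_ue(-u\alpha)$, where $u$ runs over
$\mathcal U\setminus\{-m\}$ and $|w_u|\le1/K$. Let
\[
M=[\cL^{\ve/4}],\qquad g_2=g(1-|g|^{2s})^M,\qquad g_1=g-g_2 .
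\]
Then $|g_1|,|g_2|\le|g|\le1$. Moreover, using \eqref{energy} for the last bound,
\begin{equation}\label{g12}
|g_2|\le M^{-1/(2s)},\qquad|g_1|\le M|g|^{2s},\qquad
\int|g|^{2s}\le H^{-1/2}\cL^{-2-\ve}.
\end{equation}

\emph{The contribution of $g_2$.} Write $g_2=\widehat c$. Then $c$ is supported on
$|h|\le\cL^{A+1}$ and $\|c\|_2\le K^{-1/2}$. By \eqref{g12} we have
$\int|g_1|\le\cL^{-2}$. Hence $\|c\|_\infty\le1/K+\cL^{-2}$ and $|c(-m)|\le\cL^{-2}$.
Removing the term $h=-m$ changes the integral by $O(X/\cL)$ and $\widehat c$ by
$O(\cL^{-2})$. The Main Lemma now bounds the contribution of $g_2$ by
\begin{equation}
\ll X\big(\ell^4M^{-1/(2s)}+\ell^{5/2}\cL^{-\ve/2}+\ell\cL^{-\ve}\big)\ll X\cL^{-\delta}.
\end{equation}

\emph{The contribution of $g_1$ away from the rationals.} Put $Y=\exp(2\ell^2)$. Let
$\fN$ be the union of the disjoint arcs $|\alpha-a/q|\le X^{-3/4}$ with $q\le Y$,
$(a,q)=1$. We may assume that $H$ is an integer, and we divide the circle into $H$
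intervals $J$ of length $1/H$. By Dirichlet's theorem each $J$ lies in an arc
$|\alpha-a/q|\le2/(q\sqrt H)$ with $q\le\sqrt H$. We apply Lemma \ref{arcs} with
$T=q\sqrt H/2$. The integral of $|I|^2$ over $\|\beta\|>X^{-3/4}$ is $O(X^{3/4})$, so
\[
\int_{J\setminus\fN}|S|^2\ll X\cL^2H^{-1/2}.
\]
The trigonometric polynomial $g^s$ has degree at most $sH$. Therefore
\[
\sum_J\max_J|g|^{2s}\le H\int|g|^{2s}+2\int|g^s|\,|(g^s)'|\ll H\int|g|^{2s}.
\]
With \eqref{g12} we conclude that
\begin{equation}
\int_{\alpha\notin\fN}|S|^2|g_1|\ll MX\cL^{-\ve}\ll X\cL^{-\delta}.
\end{equation}

\emph{The main term.} On $\fN$, Lemma \ref{grh} and partial summation give
\[
S(a/q+\beta)=\frac{\mu(q)}{\varphi(q)}I(\beta)+O(X^{3/4+o(1)}).
\]
There we also have $g_1(a/q+\beta)=g_1(a/q)+O(X^{-1/2})$. Further,
\[
\int_{|\beta|\le X^{-3/4}}I^2(\beta)e(-m\beta)\,d\beta=m+O(X^{3/4}).
\]
Thus the contribution of $g_1$ on $\fN$ is
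\begin{equation}
m\sum_{q\le Y}\frac{\mu^2(q)}{\varphi^2(q)}\sump_{a\,(q)}g_1(a/q)e(-am/q)+O(X^{9/10}).
\end{equation}
Replacing $g_1$ by $g$ costs $O(XM^{-1/(2s)}\log Y)=O(X\cL^{-\delta})$. We then have the
main term of \eqref{signed}, with each singular series truncated at $Y$.

It remains to bound the tail. For $1\le|n|\le X$, Rankin's method gives
\[
\sum_{q>Y}\frac{\mu^2(q)|c_q(n)|}{\varphi^2(q)}
\ll Y^{-1/\ell}\prod_{p\mid n}\Big(1+\frac{p^{1/\ell}}{p-1}\Big).
\]
The primes $p\le\cL$ contribute $O(\ell^3)$ to the product. There are $O(\cL)$ other
prime factors of $n$, and each gives a factor $1+O(1/\cL)$. So the tail is
$O(\ell^3\cL^{-2})$, and \eqref{signed} follows.

For \eqref{twin} we replace $S^2$ and $I^2$ by $|S|^2$ and $|I|^2$, and use the Main
Lemma for $R'$. The factor $m$ in the main term becomes $X-m$, and nothing else changes.
\qed

\section{Conclusion}

Our results do not reduce the total number of possible exceptions to Goldbach's
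conjecture, and they do not settle the linear case \eqref{cram}. The reason for the
latter is visible in condition (iv) of the Proposition. The Main Lemma lowers the
\emph{number} of shifts needed, but their \emph{range} must still exceed $\cL^2$, because
of \eqref{prachar}. For a polynomial of degree at least $2$ the first $K$ values spread
over a range $\gg K^2$. So the necessary condition $K/\cL\to\infty$ already meets this
requirement, and this is why Theorem 1 is sharp for every such polynomial.

\end{document}
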